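\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\OO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\codim}{codim}
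\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Smooth hypersurfaces contain no open tori]
{Smooth hypersurfaces of degree and dimension at least three contain no open tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth hypersurface of degree and dimension at least three over an
algebraically closed field of any characteristic. We show that no open subset of
$X$ carries a nontrivial action of a connected linear algebraic group. In
particular $X$ contains no open torus, even when it is rational. The proof uses
equivariant intersection theory on jet schemes and needs no resolution of
singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Many rational varieties are rational for a visible reason: they contain an
algebraic torus as an open subset. This holds for smooth projective rational
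surfaces, quadrics, flag varieties and toric varieties. Varieties with torus charts
adapted to a Calabi--Yau boundary are studied under the name \emph{cluster type}
\cite{EFM}. We consider the following question over an algebraically closed field
$k$ of arbitrary characteristic.

\begin{question}\label{qu:main}
Which smooth hypersurfaces $X\subset\PP^{n+1}$ contain an open torus? More
generally, which contain a nonempty open subset of the form $V\times\Gm$?
\end{question}

Irrationality excludes an open torus, and non-ruledness excludes $V\times\Gm$. In
characteristic zero this disposes of cubic and quartic threefolds \cite{CG,IM}, of
all smooth hypersurfaces of index one with $n\geq3$ \cite{dF}, and of very general
hypersurfaces of large degree \cite{Kollar}. Open tori are also excluded for very
general cubic fourfolds by the theory of Hodge atoms \cite{KKPY}, and for very
general quartics by \cite{BBPZ}. The theory of atoms gives further cases
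\cite{CKK}, but it rests on weak factorization in characteristic zero. In positive
characteristic, few results cover all smooth members of a family; see
\cite{IM,Murre,Ciurca} for threefolds. In any characteristic, such arguments say
nothing about the smooth rational cubics, which exist in every even dimension.

A smaller class of open subsets, the \emph{cylinders} $V\times\Aff^1$, has a large
literature, surveyed in \cite{CPPZ}. The earlier result closest to ours is the
theorem of Cheltsov--Park--Won \cite{CPW}: in characteristic zero, the complement
of a hypersurface section of a smooth cubic surface is never a cylinder.

Hyperplanes and smooth quadrics contain $\Aff^n$, and hence a torus. The following
theorem therefore answers Question~\ref{qu:main} completely for $n\geq3$.

\begin{thm}\label{thm:main}
Let $X\subset\PP^{n+1}_k$ be a smooth hypersurface of degree $d\geq3$ and dimension
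$n\geq3$. Then no nonempty open subset of $X$ is isomorphic to a product
$V\times\Gm$.
\end{thm}

We deduce it from a statement that holds in all positive dimensions.

\begin{thm}\label{thm:polar}
Let $X\subset\PP^{n+1}_k$ be a smooth hypersurface of degree $d\geq3$ and dimension
$n\geq1$. Then the complement of a hypersurface section of $X$ is never isomorphic
to a product $V\times\Gm$.
\end{thm}

\begin{cor}\label{cor:main}
Let $X\subset\PP^{n+1}_k$ be a smooth hypersurface of degree $d\geq3$.
\begin{enumerate}
\item If $n\geq3$, every action of a smooth connected linear algebraic group on an
open subset of $X$ is trivial.
\item If $n\geq3$, every birational map $\Gm^n\dashrightarrow X$ contracts a divisor
of $\Gm^n$. In particular $X$ is not of cluster type.
\item If $n\geq2$ and $d$ is invertible in $k$, then $X$ meets every nonempty open
subset of $\PP^{n+1}$ that is isomorphic to a product $V\times\Gm$.
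\end{enumerate}
\end{cor}

\begin{rem}
The hypotheses of Theorem~\ref{thm:main} are needed. Cubic surfaces contain tori,
and there are singular toric hypersurfaces of every degree. Nor can the product be
replaced by a fibration. In characteristic zero, projection from a line fibers an
open subset of any smooth cubic of dimension at least three in conics with two
points removed.
\end{rem}

\begin{rem}
We do not prove irrationality. If $X$ is ruled, it shares with some $V\times\PP^1$
the complement of a multisection. Theorem~\ref{thm:main} excludes the case in which
this multisection consists of at most two sections. Whether a smooth hypersurface of
degree at least four can be rational in positive characteristic is not decided here.
\end{rem}

\subsection{Summary}

Let $\widehat X$ be the affine cone over $X$, and let $J_M$ be its scheme of jets
modulo $t^M$. A torus of rank two acts on $J_M$ by scaling $\widehat X$ and by
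scaling $t$. We write $H$ and $u$ for the two equivariant parameters. Suitably
normalized, the multidegree of an invariant cycle on $J_M$ has a unique expansion in
the functions
\[
 (H+au)^i s_a,\qquad
 s_a=\frac{\prod_{0\leq j<a}(H+ju)^{n+2}}{\prod_{0\leq j<da}(dH+ju)},
 \qquad a\geq0,\quad 0\leq i\leq n.
\]
Here $s_a$ is the class of the jets divisible by $t^a$. These functions and their
interpretation on a loop space go back to Givental \cite{Givental}.
Arkhipov--Kapranov \cite{AK} used arc schemes in the same spirit for toric varieties.

We study the coefficient $\varphi_a$ of $s_a$. Setting $u=0$ in these coefficients
gives a functional $\chi$. Informally, $\chi$ is the character of the small quantum
cohomology that belongs to the multiple eigenvalue of $H$, although we never use
quantum cohomology. We prove two properties.

First, let $\ell<d$ be a prime that does not divide $d$. Suppose that a cycle
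contains none of the jets $x,tx,\dots,t^ex$ for general $x\in\widehat X$. Then
$\varphi_0,\dots,\varphi_e$ vanish on it modulo $\ell$
(Proposition~\ref{prop:vanishing}). The proof is a descent along $t\mapsto t^\ell$,
which works because $\ell$ divides $d!$. It is an algebraic analogue of the
comparison between a Hamiltonian map and its $\ell$-th iterate, due to Seidel
\cite{Seidel} and Shelukhin--Zhao \cite{SZ}. That comparison was applied to the point
class by Shelukhin \cite{Shelukhin} and by \c{C}ineli--Ginzburg--G\"urel \cite{CGG}.

Second, $\chi$ is multiplicative when two jets are made to collide
(Proposition~\ref{prop:collision}).

The two ends of a chart $V\times\Gm$ define two contact loci $C_0$ and $C_\infty$ in
the sense of \cite{ELM}. Let $e$ be the degree of the curves $\{v\}\times\Gm$. When
$C_0$ and $C_\infty$ collide, the jets divisible by $t^e$ appear with multiplicity
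one. Together with the two properties, this gives
$\chi(C_0)\chi(C_\infty)\equiv1\pmod\ell$. But the first property also forces one of
the two factors to vanish modulo $\ell$.

Section~\ref{sec:jets} constructs the functionals. Section~\ref{sec:properties}
establishes their two properties. Section~\ref{sec:charts} applies them to torus
charts and proves the results stated above.

\section{Cycles on jet schemes}\label{sec:jets}

Let $X=\{F=0\}\subset\PP^{N-1}$ be smooth of degree $d\geq3$ and dimension
$n=N-2\geq1$. Put $\iota=N-d$. In Sections~\ref{sec:jets} and~\ref{sec:properties}
we assume $\iota\geq1$. For a closed subset $Z\subset X$, we write
$\widehat Z\subset\Aff^N$ for its affine cone. We fix a prime $\ell$ with
\[
 \ell<d,\qquad \ell\nmid d,
\]
for example a prime factor of $d-1$. It may equal the characteristic of $k$. Set
$\Lambda=\mathbb Z_{(\ell)}$.

\subsection{Multidegrees}

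Let $T=\Gm^2$, with character lattice $\mathbb ZH\oplus\mathbb Zu$. For a $T$-scheme
$Y$, let $A(Y)$ be its equivariant Chow group with coefficients in $\Lambda$
\cite{EG}. By \cite[Theorem~2.1]{Brion}, the $\Lambda[H,u]$-module $A(Y)$ is generated
by the classes of invariant subvarieties $W\subset Y$, subject to the relations
\begin{equation}\label{eq:brion}
 \lambda\cdot[W]=[\dv(g)],
\end{equation}
where $g$ is a nonzero rational function of weight $\lambda$ on $W$. If $Y$ is closed
in a representation $E$ of $T$, the image of $\xi\in A(Y)$ in $A(E)=\Lambda[H,u]$ is
the \emph{multidegree} $\mdeg(\xi)$.

A class can be intersected with a list of semi-invariant regular functions. The
result is a class on their common zero locus, the localized top Chern class of
\cite[\S14.1]{Fulton}. This operation multiplies the multidegree by the product of
the weights. It does not require the intersection to be proper.

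For integers $M\geq K\geq1$, put
\[
 J_{M,K}=\bigl\{f\in(k[t]/t^M)^N:F(f)\equiv0\bmod t^K\bigr\}\subset\Aff^{NM},
 \qquad J_M=J_{M,M}.
\]
We give the coefficients of $t^j$ in $f$ the weight $H+ju$. The coefficient of $t^j$
in $F(f)$ then has weight $dH+ju$.

\begin{definition}
For $\xi\in A(J_{M,K})$, set
\[
 \Psi(\xi)=\frac{\mdeg(\xi)}{\prod_{0\leq j<K}(dH+ju)}\in\mathbb Q(H,u).
\]
The \emph{codimension} of a homogeneous class $\xi$ is $NM-K-\dim\xi$. The function
$\Psi(\xi)$ is homogeneous of this degree.
\end{definition}

\subsection{A lattice of rational functions}

For $a\geq0$ and $0\leq i\leq n$, put
\[
 s_a=\frac{\prod_{0\leq j<a}(H+ju)^N}{\prod_{0\leq j<da}(dH+ju)},
 \qquad s_{a,i}=(H+au)^is_a.
\]
Thus $s_{a,i}$ has degree $\iota a+i$. Let $\cM_{\geq a}$ be the $\Lambda[u]$-span of
the $s_{b,i}$ with $b\geq a$, and let $\cM=\cM_{\geq0}$.

\begin{lem}\label{lem:lattice}
The $s_{a,i}$ form a $\Lambda[u]$-basis of $\cM$, and each $\cM_{\geq a}$ is stable
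under multiplication by $H$. Let $\varphi_a:\cM\to\Lambda[u]$ be the coefficient of
$s_{a,0}=s_a$. Then
\begin{equation}\label{eq:eigen}
 \varphi_a\bigl((H+au)R\bigr)\equiv0\pmod\ell\qquad\text{for all }R\in\cM.
\end{equation}
\end{lem}

\begin{proof}
Along $H+au=0$, the function $s_{a,i}$ vanishes to order exactly $i$, and every $s_b$
with $b>a$ vanishes to order $N-1=n+1$. Expanding a linear relation along $H=0$, then
along $H+u=0$, and so on, we see that all its coefficients vanish.

The definition of $s_a$ gives
\begin{equation}\label{eq:relation}
 (H+au)^{n+1}s_a=d\prod_{j=1}^{d-1}\bigl(d(H+(a+1)u)-ju\bigr)\cdot s_{a+1}.
\end{equation}
Since $d-1\leq n$, the right side lies in $\cM_{\geq a+1}$. This proves stability
under $H$.

For \eqref{eq:eigen}, write
\[
 (H+au)s_{b,i}=(H+bu)s_{b,i}+(a-b)u\,s_{b,i}.
\]
The functional $\varphi_a$ vanishes on the second term, whether or not $b=a$. If
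$i<n$, the first term is $s_{b,i+1}$, on which $\varphi_a$ also vanishes. If $i=n$,
the first term is given by \eqref{eq:relation}, where the coefficient of $s_{b+1,0}$
is $\pm d!\,u^{d-1}$. This is divisible by $\ell$.
\end{proof}

\subsection{Generators}

Write $J=J_{M,K}$. Let $J^{\geq a}\subset J$ be the subscheme of jets divisible by
$t^a$, and let $J^a=J^{\geq a}\setminus J^{\geq a+1}$.

Suppose that $da<K$. A point of $J^{\geq a}$ has the form $f=t^ag$, where $g$ is
defined modulo $t^{M-a}$ and $F(g)\equiv0\bmod t^{K-da}$. Since
$\widehat X\setminus\{0\}$ is smooth, the map $f\mapsto g(0)$ presents $J^a$ as a
tower of affine bundles over $\widehat X\setminus\{0\}$. In particular $J^a$ is smooth
and irreducible of dimension $NM-K-\iota a$. The torus acts on $g(0)$ through the
single character $H+au$. Pull-back therefore gives a surjection
\begin{equation}\label{eq:stratum}
 \CH(X)\otimes\Lambda[u]\longrightarrow A(J^a).
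\end{equation}
The same holds over any closed subset of $X$.

For a subvariety $Z\subset X$, consider the subvariety
\[
 \bigl\{f=t^ag:g(0)\in\widehat Z\bigr\}\subset\Aff^{NM}.
\]
On it, $F(f)$ is divisible by $t^{da+1}$. Intersecting it with the coefficients of
$t^j$ in $F(f)$ for $da<j<K$, we obtain a class $[a,Z]\in A(J^{\geq a})$. Where
$g(0)\neq0$ these equations cut out the affine bundles above. Hence $[a,Z]$ restricts
on $J^a$ to the pull-back of $[Z]$. Multiplying the weights gives
\begin{equation}\label{eq:basic}
 \Psi([a,Z])=\frac{\deg Z}{d}\,s_{a,\codim_XZ}.
\end{equation}

\begin{lem}\label{lem:generators}
Let $a_0=\lceil K/d\rceil$.
\begin{enumerate}
\item For $a<a_0$, every class in $A(J^{\geq a})$ is a $\Lambda[u]$-linear combination
of classes $[a,Z]$, plus a class from $A(J^{\geq a+1})$.
\item Every nonzero homogeneous class in $A(J^{\geq a_0})$ has codimension at least
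$\iota K/d$.
\item For $a\leq a_0$, we have $\Psi(A(J^{\geq a}))\subset\cM_{\geq a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:stratum} and the localization sequence.

The scheme $J^{\geq a_0}$ is the linear space of all $f$ divisible by $t^{a_0}$. Its
fundamental class generates $A(J^{\geq a_0})$ over $\Lambda[H,u]$, and
\[
 \Psi([J^{\geq a_0}])=s_{a_0}\prod_{K\leq j<da_0}(dH+ju).
\]
This function has degree $Na_0-K\geq\iota K/d$, which proves (2). It lies in
$\cM_{\geq a_0}$ by Lemma~\ref{lem:lattice}, which proves (3) for $a=a_0$. The other
cases of (3) follow by descending induction from (1) and \eqref{eq:basic}, because $d$
is a unit of $\Lambda$.
\end{proof}

\begin{definition}
For $\xi\in A(J_{M,K})$, write $\varphi_a(\xi)=\varphi_a(\Psi(\xi))$ and
\[
 \chi(\xi)=\sum_{a\geq0}\varphi_a(\xi)\big|_{u=0}\in\Lambda.
\]
\end{definition}

Thus $\chi(u\xi)=0$. If $\xi$ is homogeneous of codimension $\kappa$, then
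$\chi(\xi)=\varphi_{\kappa/\iota}(\xi)$ when $\iota$ divides $\kappa$, and
$\chi(\xi)=0$ otherwise.

\section{Vanishing and multiplicativity}\label{sec:properties}

\subsection{Vanishing modulo \texorpdfstring{$\ell$}{l}}

\begin{definition}
Let $e\geq0$ with $de<K$. A closed invariant subset $Y\subset J_{M,K}$ is
\emph{$e$-negligible} if, for general $x\in\widehat X$, it contains none of the jets
$x,tx,\dots,t^ex$.
\end{definition}

\begin{prop}\label{prop:vanishing}
If $Y\subset J_{M,K}$ is $e$-negligible, then $\varphi_a(\xi)\equiv0\pmod\ell$ for all
$\xi\in A(Y)$ and all $a\leq e$.
\end{prop}

\begin{proof}
We use induction on $e$, for all $M\geq K>de$ at once. Write $J=J_{M,K}$, and let
$\bar\varphi_a$ be the reduction of $\varphi_a$, with values in $\mathbb F_\ell[u]$.

{\it Step 1. The case $e=0$.}
If $f\in Y$, then the constant jet $f(0)=\lim_{z\to0}f(zt)$ lies in $Y$. Hence
$Y\cap J^0$ lies over a proper closed subset $B\subset X$. By \eqref{eq:stratum} over
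$B$, the image of $\xi$ in $A(J)$ is a $\Lambda[u]$-linear combination of classes
$[0,Z]$ with $Z\subset B$, plus a class from $A(J^{\geq1})$. So $\varphi_0(\xi)=0$ by
\eqref{eq:basic} and Lemma~\ref{lem:generators}(3).

From now on let $e\geq1$, and fix $a\leq e$.

{\it Step 2. Reduction to jets in $t^\ell$.}
For $0\leq r<\ell$, let $J^{(r)}\subset J$ be the locus of jets of the form
$t^rg(t^\ell)$. Suppose that an invariant subvariety $W\subset Y$ lies in no
$J^{(r)}$. Then two coordinates, of weights $H+ju$ and $H+j'u$ with
$j\not\equiv j'\pmod\ell$, are both nonzero on $W$. Their ratio has weight $(j-j')u$,
and $j-j'$ is a unit of $\Lambda$. By \eqref{eq:brion}, $u[W]$ is a combination of
invariant subvarieties of $Y$ of smaller dimension.

By induction on the dimension, some $u^m\xi$ is therefore a $\Lambda[H,u]$-linear
combination of classes $[W]$ with $W\subset Y\cap J^{(r)}$, for various $r$. By
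\eqref{eq:eigen}, we have $\bar\varphi_a(P\cdot[W])=P(-au,u)\bar\varphi_a([W])$ for
$P\in\Lambda[H,u]$. Since $\mathbb F_\ell[u]$ is a domain, it suffices to show that
$\bar\varphi_a([W])=0$ for such $W$. If $r>e$, then $W\subset J^{\geq e+1}$, and this
follows from Lemma~\ref{lem:generators}(3). So assume $r\leq e$.

{\it Step 3. A functional on a smaller jet scheme.}
Put
\[
 M'=\Bigl\lceil\frac{M-r}{\ell}\Bigr\rceil,\qquad
 K'=\Bigl\lceil\frac{K-dr}{\ell}\Bigr\rceil,\qquad
 e'=\Bigl\lfloor\frac{e-r}{\ell}\Bigr\rfloor .
\]
Then $M'\geq K'>de'$ and $e'<e$. The map $\nu:g\mapsto t^rg(t^\ell)$ identifies
$J'=J_{M',K'}$ with $J^{(r)}$, and $\nu^{-1}(Y)$ is $e'$-negligible.

We mark with a prime the objects attached to $J'$. The map $\nu$ is equivariant for the
isogeny of tori given by $H'=H+ru$ and $u'=\ell u$. Changing the group and pushing
forward defines $\nu_*:A(J')\to A(J)$. Since $\nu$ is induced by a linear embedding of
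the ambient spaces,
\[
 \Psi(\nu_*\xi')=G\cdot\Psi'(\xi')(H+ru,\ell u)
\]
for a rational function $G$ that does not depend on $\xi'$. The $\Lambda$-linear map
$\lambda=\bar\varphi_a\circ\nu_*$ has the following properties.
\begin{itemize}
\item[(i)] $\lambda(\xi')$ depends only on $\Psi'(\xi')$.
\item[(ii)] $\lambda(u'\xi')=0$, because $u'=\ell u$.
\item[(iii)] $\lambda(H'\xi')=(r-a)u\,\lambda(\xi')$, by \eqref{eq:eigen}.
\item[(iv)] $\lambda$ vanishes on classes from $A(J'^{\,\geq e'+1})$, because
$r+\ell(e'+1)>e$.
\end{itemize}

Let $c_{b,i}(\xi')\in\Lambda$ be the value at $u'=0$ of the coefficient of $s'_{b,i}$
in $\Psi'(\xi')$. By Lemma~\ref{lem:generators} and \eqref{eq:basic}, the part of this
expansion with $b>e'$ equals $\Psi'(\eta)$ for a class $\eta$ from
$A(J'^{\,\geq e'+1})$. Also $s'_{b,i}=\Psi'\bigl((H'+bu')^i[b,X]\bigr)$. Hence (i)--(iv)
give
\begin{equation}\label{eq:lambda}
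 \lambda(\xi')=\sum_{b=0}^{e'}\sum_{i=0}^n
 c_{b,i}(\xi')\bigl((r-a)u\bigr)^i\lambda([b,X])
 \qquad\text{for all }\xi'\in A(J').
\end{equation}

{\it Step 4. Conclusion.}
Suppose that $a\equiv r\pmod\ell$. Then only the terms with $i=0$ survive in
\eqref{eq:lambda}. For $\xi'=[\nu^{-1}W]$ and $b\leq e'$, the induction hypothesis
gives $c_{b,0}(\xi')\equiv0\pmod\ell$. So $\bar\varphi_a([W])=0$.

Suppose that $a\not\equiv r\pmod\ell$. Apply \eqref{eq:lambda} to
$\xi'=(H'+bu')^{n+1}[b,X]$. By \eqref{eq:relation}, $c_{b',i}(\xi')=0$ for $b'\leq b$.
Hence $((r-a)u)^{n+1}\lambda([b,X])$ is a combination of the $\lambda([b',X])$ with
$b<b'\leq e'$. Descending induction shows that $\lambda([b,X])=0$ for all $b\leq e'$.
So $\lambda=0$, and again $\bar\varphi_a([W])=0$.
\end{proof}

\subsection{Collision of two jets}

Let $\cJ\subset\Aff^1\times\Aff^{2NM}$ be the scheme of pairs $(c,f)$, where
$f\in k[t]^N$ has degree less than $2M$ and
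\[
 F(f)\equiv0\bmod t^M(t-c)^M .
\]
It is $T$-invariant when $c$ is given the weight $-u$. Its fiber over $c=0$ is
$J_{2M}$. By the Chinese remainder theorem, the open part $\cJ^*=\{c\neq0\}$ is a
product:
\begin{equation}\label{eq:crt}
 \cJ^*\simeq\Gm\times J_M\times J_M,\qquad
 (c,f)\longmapsto\bigl(c,\ f(ct)\bmod t^M,\ f(c+ct)\bmod t^M\bigr).
\end{equation}
In this description, all coordinates on $J_M\times J_M$ have weight $H$.

Let $\alpha,\beta\in A(J_M)$. Restrict them to the subgroup of $T$ that scales
$\widehat X$, take their exterior product, and pull it back by \eqref{eq:crt}. This
gives a class $\alpha\boxtimes\beta\in A(\cJ^*)$, which depends only on $\alpha$ and
$\beta$ modulo $u$. Choose an extension $\gamma\in A(\cJ)$ of $\alpha\boxtimes\beta$,
and let $\gamma_0\in A(J_{2M})$ be its intersection with the function $c$. Two
extensions differ by a class from $A(J_{2M})$, so $\gamma_0$ is well defined modulo
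$uA(J_{2M})$. Hence $\chi(\gamma_0)$ is a well-defined bilinear function of
$(\alpha,\beta)$.

\begin{prop}\label{prop:collision}
If $\alpha$ and $\beta$ are homogeneous of codimension less than $\iota M/d$, then
$\chi(\gamma_0)=\chi(\alpha)\chi(\beta)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:generators}, we may assume that $\alpha=[a,Z]$ and $\beta=[b,Z']$,
with $da<M$ and $db<M$. By \eqref{eq:basic}, we must show that $\chi(\gamma_0)$ equals
$1$ if $Z=Z'=X$, and $0$ otherwise.

Let $\Gamma\subset\Aff^1\times\Aff^{2N}$ be the closure of the variety
\[
 \bigl\{(c,g):c\neq0,\ \deg g\leq1,\ g(0)\in\widehat Z,\ g(c)\in\widehat{Z'}\bigr\}.
\]
On $\Gamma$ the polynomial $F(g)$ is divisible by $t(t-c)$. So the fiber $\Gamma_0$
over $c=0$ defines a class $[\Gamma_0]\in A(J_2)$, of codimension
$\kappa=\codim_XZ+\codim_XZ'$. Put
\[
 R=\Psi([\Gamma_0])=\frac{\mdeg[\Gamma_0]}{dH\,(dH+u)}\in\cM.
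\]

Now consider the variety of pairs $(c,f)$ such that
\[
 f=t^a(t-c)^bg,\qquad \deg g<2M-a-b,\qquad \bigl(c,\ g\bmod t(t-c)\bigr)\in\Gamma .
\]
On it, $F(f)=t^{da+1}(t-c)^{db+1}\rho$ for a polynomial $\rho$. The coefficients of the
remainder of $\rho$ modulo $t^{M-da-1}(t-c)^{M-db-1}$ have the weights $dH+ju$ with
$d(a+b)+2\leq j<2M$. Intersecting with them gives a class $\gamma\in A(\cJ)$. Over
$c\neq0$, this construction is the product of those defining $[a,Z]$ and $[b,Z']$, up
to an invertible linear change of the equations. So $\gamma$ extends
$\alpha\boxtimes\beta$. The intersections commute with one another, and multiplying the
weights gives
\[
 \Psi(\gamma_0)=s_{a+b}\cdot R\bigl(H+(a+b)u,\,u\bigr).
\]
The operation on the right sends $s_{m,i}$ to $s_{m+a+b,i}$. Therefore
$\chi(\gamma_0)=\chi([\Gamma_0])$.

Suppose that $Z=Z'=X$. The condition $t(t-c)\mid F(g)$ consists of two equations, of
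weights $dH$ and $dH+u$. Since $\dim J_2=2N-2$, no component of their zero scheme lies
over $c=0$. Its cycle is thus $[\Gamma]$, and $R=1$.

Otherwise $\kappa>0$. If $\chi([\Gamma_0])\neq0$, then $\kappa=\iota m$ with $m\geq1$,
and $R$ is a nonzero multiple of $s_m$ plus a combination of the $s_{m',i}$ with
$m'<m$. The function $s_m$ has a pole along $dH+(dm-1)u=0$, and the other terms do
not. But $dm-1\geq2$, while $R$ has no poles outside $H(dH+u)=0$. This contradiction
shows that $\chi([\Gamma_0])=0$.
\end{proof}

\section{Torus charts}\label{sec:charts}

Let $X=\{F=0\}$ be as in Theorem~\ref{thm:polar}, with homogeneous coordinate ring
$S=k[x_1,\dots,x_N]/(F)$. Suppose, for a contradiction, that
\[
 U=X\setminus\{g=0\}\simeq V\times\Gm
\]
for a nonzero form $g\in S$ of degree $\delta>0$.

\subsection{Monomial forms}

The variety $V$ is smooth and affine. Replacing $V$ by a principal open subset replaces
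$g$ by a multiple of $g$, so we may shrink $V$ freely. The indeterminacy locus of
$V\times\PP^1\dashrightarrow X$ has codimension at least two, so it does not dominate
$V$. We may thus assume that the chart extends to a morphism
\[
 \psi:V\times\PP^1\longrightarrow X,\qquad \psi^*\OO(1)\simeq\OO_{\PP^1}(e),\quad e\geq1.
\]
It is given by a vector $P(v;y,z)$ of binary forms of degree $e$ in $y,z$, with
coefficients in $\OO(V)$ and without common zeros on $V\times\PP^1$. The coordinate on
$\Gm$ is $y/z$.

The Jacobian of $\psi$ does not vanish on $V\times\Gm$. Its divisor is therefore
$k_0\{y=0\}+k_\infty\{z=0\}$, with $k_0,k_\infty\geq0$. Taking degrees on
$\{v\}\times\PP^1$ gives
\begin{equation}\label{eq:canonical}
 k_0+k_\infty+2=\iota e.
\end{equation}
In particular $\iota\geq1$, so the previous sections apply.

Call a nonzero form $G\in S$ \emph{monomial} if
$G(P(v;y,z))=p(v)\,y^{\alpha(G)}z^{\beta(G)}$ for some $p\in\OO(V)$. In this case
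\begin{equation}\label{eq:monomial}
 \alpha(G)+\beta(G)=e\deg G.
\end{equation}

\begin{lem}\label{lem:monomial}
There are an integer $m\geq1$ and a finite set $\cG$ of monomial forms, containing
$g$, with the following properties.
\begin{enumerate}
\item Each $g^mx_i$ is a sum of elements of $\cG$ of degree $m\delta+1$.
\item Some $G_*\in\cG$ has degree $m\delta$ and satisfies $\alpha(G_*)=m\alpha(g)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $g(P(v;y,1))$ is a unit of $\OO(V)[y^{\pm1}]$, so $g$ is monomial. Each
term $p(v)y^jz^{e-j}$ of the $i$-th coordinate of $P$ is a section of $\OO(1)$ on $U$,
and $y/z$ is a function on $U$. For large $m$, the products of these finitely many
sections with $g^m$ lie in $S$. The nonzero products are monomial, and together with
$g$ they form the required set.
\end{proof}

We fix lifts of the elements of $\cG$ to homogeneous polynomials. We also fix an
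integer
\[
 M>e\cdot\max(d,\ m\delta+1).
\]

\subsection{The two contact loci}

Let $C_0,C_\infty\subset J_M$ be the closures of the sets of jets
\[
 w(t)\,P\bigl(v(t);\,t\,y(t),\,1\bigr)\qquad\text{and}\qquad
 w(t)\,P\bigl(v(t);\,1,\,t\,y(t)\bigr),
\]
respectively. Here $v\in V(k[t]/t^M)$, and $w,y$ are units of $k[t]/t^M$. Both sets are
irreducible and $T$-invariant. For $G\in\cG$ we have
\begin{equation}\label{eq:contact}
 t^{\alpha(G)}\mid G(f)\ \text{ on }C_0,\qquad
 t^{\beta(G)}\mid G(f)\ \text{ on }C_\infty .
\end{equation}

\begin{lem}\label{lem:dimension}
We have $\dim C_0+\dim C_\infty\geq2(n+1)M-\iota e$.
\end{lem}

\begin{proof}
Consider the morphism of smooth varieties
\[
 V\times\Aff^1\times\Gm\longrightarrow\widehat X\setminus\{0\},\qquad
 (v,\sigma,w)\longmapsto w\,P(v;\sigma,1).
\]
Its Jacobian determinant is locally a unit times $\sigma^{k_0}$. The jet schemes modulo
$t^M$ of both sides are smooth of dimension $(n+1)M$. The differential of the induced
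map at a jet is the Jacobian matrix along that jet, acting on $(k[t]/t^M)^{n+1}$.

Suppose that $\sigma(t)$ has order one. Lifting the jet to an arc, we get a matrix over
$k[[t]]$ whose determinant has order $k_0$. So the kernel of the differential has
dimension at most $k_0$. Such jets form a smooth locally closed subvariety of
codimension one. In any characteristic, the dimension of the image of a smooth variety
is at least the generic rank of the differential. Hence $\dim C_0\geq(n+1)M-k_0-1$. The
same argument applies to $C_\infty$, and we conclude by \eqref{eq:canonical}.
\end{proof}

Let $C\subset\cJ$ be the closure of $\Gm\times C_0\times C_\infty\subset\cJ^*$. Let
$\gamma_0$ be the cycle of the Cartier divisor $C\cap\{c=0\}$ of $C$.

\begin{prop}\label{prop:multiplicity}
The codimensions of $C_0$ and $C_\infty$ add up to $\iota e$, and
$\chi(\gamma_0)\equiv1\pmod\ell$.
\end{prop}

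\begin{proof}
Let $\cY\subset\cJ$ be the closed subscheme on which
\[
 t^{\alpha(G)}(t-c)^{\beta(G)}\ \text{ divides }\ G(f)\qquad\text{for all }G\in\cG.
\]
By \eqref{eq:contact}, it contains $C$. By \eqref{eq:monomial}, on its fiber $\cY_0$
over $c=0$ we have
\begin{equation}\label{eq:fiber}
 t^{e\deg G}\mid G(f)\qquad\text{for all }G\in\cG.
\end{equation}
Fix $x\in\widehat X$ with $g(x)\neq0$. Then $x=wP(v;y,1)$ for some $v\in V$ and
$w,y\in k^\times$.

{\it Step 1. The point $(0,t^ex)$ lies on $C$.}
The polynomial $f_c(t)=wP(v;yt,t-c)$ satisfies $F(f_c)=0$. For $c\neq0$, its two jets
in \eqref{eq:crt} lie in $C_0$ and $C_\infty$, because $P$ is homogeneous in its last
two arguments. So $(c,f_c)\in C$ for all $c$, and $f_0=t^ex$.

{\it Step 2. No point $(0,t^ax)$ with $a<e$ lies on $C$.}
Indeed, $g(t^ax)=t^{a\delta}g(x)$ violates \eqref{eq:fiber}.

{\it Step 3. The local structure at $t^ex$.}
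Let $\OO$ be the local ring of $\cY_0$ at $t^ex$, and let $f\in\OO[t]^N$ be the
universal polynomial. By \eqref{eq:fiber}, $g(f)=t^{e\delta}q$ with $q\in\OO[t]$. The
constant term of $q$ is a unit, since its residue is $g(x)$. Now use
Lemma~\ref{lem:monomial}(1), \eqref{eq:fiber}, and $F(f)\equiv0\bmod t^{2M}$. They give
\[
 t^{em\delta}q^mf_i=g(f)^mf_i\equiv0\bmod t^{e(m\delta+1)}
 \qquad(1\leq i\leq N).
\]
Hence $t^e$ divides $f$. So near $t^ex$, the scheme $\cY_0$ is a closed subscheme of
the stratum $J_{2M}^e$, and the same holds for $C\cap\{c=0\}$.

This stratum is smooth and irreducible of dimension $2(n+1)M-\iota e$. By
Lemma~\ref{lem:dimension}, the scheme $C\cap\{c=0\}$ has pure dimension at least
$2(n+1)M-\iota e$. By Step~1 it contains $t^ex$. The two schemes therefore coincide
near $t^ex$, and equality holds in Lemma~\ref{lem:dimension}. This proves the first
assertion.

{\it Step 4. The value of $\chi$.}
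By Steps~2 and~3,
\[
 \gamma_0=\bigl[\,\overline{J_{2M}^e}\,\bigr]+D,
\]
where the support of $D$ is $e$-negligible. Both cycles have codimension $\iota e$, so
$\chi=\varphi_e$ on them. The first differs from $[e,X]$ by a class from
$A(J_{2M}^{\geq e+1})$, so $\varphi_e$ takes the value $1$ on it.
Proposition~\ref{prop:vanishing} gives $\varphi_e(D)\equiv0\pmod\ell$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
The class $[C]$ extends $[C_0]\boxtimes[C_\infty]$. The codimensions of $C_0$ and
$C_\infty$ are nonnegative and add up to $\iota e<\iota M/d$.
Propositions~\ref{prop:collision} and~\ref{prop:multiplicity} therefore give
\[
 \chi([C_0])\,\chi([C_\infty])\equiv1\pmod\ell .
\]
So the codimensions are $\iota a$ and $\iota b$ for integers $a,b\geq0$ with $a+b=e$,
and both $\varphi_a([C_0])$ and $\varphi_b([C_\infty])$ are nonzero modulo $\ell$.

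By Proposition~\ref{prop:vanishing}, $C_0$ is not $a$-negligible. As $\widehat X$ is
irreducible, there is an $a'\leq a$ such that $t^{a'}x\in C_0$ for all
$x\in\widehat X$. Applying \eqref{eq:contact} with $x$ general, we get
$\alpha(G)\leq a\deg G$ for all $G\in\cG$. In the same way, $\beta(G)\leq b\deg G$. By
\eqref{eq:monomial}, both inequalities are equalities. Hence
\[
 \alpha(G_*)=am\delta=m\alpha(g),
\]
which contradicts Lemma~\ref{lem:monomial}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After shrinking $V$, we may assume that the open subset $V\times\Gm$ is affine. Its
complement then has pure codimension one. For $n\geq3$, the Grothendieck--Lefschetz
theorem gives $\Pic X=\mathbb Z\cdot\OO(1)$ in every characteristic
\cite[Exp.~XII, Cor.~3.7]{SGA2}. So the complement is the support of a hypersurface
section, and Theorem~\ref{thm:polar} applies.
\end{proof}

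\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) A smooth connected linear algebraic group over $k$ is generated by subgroups
isomorphic to $\Ga$ or $\Gm$. Suppose that one of these acts nontrivially on an open
subset of $X$. By Rosenlicht's theorems on quotients and on cross-sections for
connected solvable groups \cite{Rosenlicht}, a smaller invariant open subset has a
geometric quotient $V$, and the quotient map has a section. Its generic fiber is a
quotient of $\Ga$ or $\Gm$ by a finite subgroup scheme over $k(V)$. It is thus
isomorphic to $\Aff^1$ or $\Gm$. After shrinking $V$, we find an open subset
$V\times\Gm$ of $X$, contrary to Theorem~\ref{thm:main}.

(2) If no divisor is contracted, then by Zariski's main theorem the map is an open
immersion outside a closed subset of codimension at least two. This subset does not
dominate $\Gm^{n-1}$. So the map embeds some $V\times\Gm$ as an open subset of $X$,
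contrary to Theorem~\ref{thm:main}.

(3) Suppose that $U\simeq V\times\Gm$ is open in $\PP^{n+1}\setminus X$. The
hypersurface $X'=\{x_0^d=F\}\subset\PP^{n+2}$ is smooth of dimension $n+1\geq3$. The
preimage $U'\subset X'$ of $U$ is a $\mu_d$-torsor over $U$. Since $V$ is smooth, we
have $\Pic U=\Pic V$. After shrinking $V$, the torsor is therefore given by an equation
$w^d=p(v)s^j$, where $p$ is a unit and $s$ is the coordinate on $\Gm$. The formula
$z\cdot(v,s,w)=(v,z^ds,z^jw)$ defines a nontrivial action of $\Gm$ on $U'$, contrary
to (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK}
S.~Arkhipov and M.~Kapranov,
\emph{Toric arc schemes and quantum cohomology of toric varieties},
Math. Ann. \textbf{335} (2006), 953--964.

\bibitem{BBPZ}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, and Z.~Zhang,
\emph{Stable irrationality of quartic hypersurfaces},
arXiv:2611.15702.

\bibitem{Brion}
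M.~Brion,
\emph{Equivariant Chow groups for torus actions},
Transform. Groups \textbf{2} (1997), 225--267.

\bibitem{CKK}
L.~F. Cavenaghi, L.~Katzarkov, and M.~Kontsevich,
\emph{$9\frac12$ lectures in atom theory},
arXiv:2612.15096.

\bibitem{CPPZ}
I.~Cheltsov, J.~Park, Yu.~Prokhorov, and M.~Zaidenberg,
\emph{Cylinders in Fano varieties},
EMS Surv. Math. Sci. \textbf{8} (2021), 39--105.

\bibitem{CPW}
I.~Cheltsov, J.~Park, and J.~Won,
\emph{Affine cones over smooth cubic surfaces},
J. Eur. Math. Soc. \textbf{18} (2016), 1537--1564.

\bibitem{CGG}
E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel,
\emph{From pseudo-rotations to holomorphic curves via quantum Steenrod squares},
Int. Math. Res. Not. (2022), no.~3, 2274--2297.

\bibitem{Ciurca}
T.~Ciurca,
\emph{Prym varieties and cubic threefolds over $\mathbb Z$},
preprint, 2024.

\bibitem{CG}
C.~H. Clemens and P.~A. Griffiths,
\emph{The intermediate Jacobian of the cubic threefold},
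Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem{dF}
T.~de~Fernex,
\emph{Birationally rigid hypersurfaces},
Invent. Math. \textbf{192} (2013), 533--566; erratum, \textbf{203} (2016), 675--680.

\bibitem{EG}
D.~Edidin and W.~Graham,
\emph{Equivariant intersection theory},
Invent. Math. \textbf{131} (1998), 595--634.

\bibitem{ELM}
L.~Ein, R.~Lazarsfeld, and M.~Musta\c{t}\u{a},
\emph{Contact loci in arc spaces},
Compos. Math. \textbf{140} (2004), 1229--1244.

\bibitem{EFM}
J.~Enwright, F.~Figueroa, and J.~Moraga,
\emph{Log Calabi--Yau pairs of birational complexity zero},
preprint, 2024.

\bibitem{Fulton}
W.~Fulton,
\emph{Intersection theory}, second ed., Springer, Berlin, 1998.

\bibitem{Givental}
A.~B. Givental,
\emph{Homological geometry I. Projective hypersurfaces},
Selecta Math. (N.S.) \textbf{1} (1995), 325--345.

\bibitem{SGA2}
A.~Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz
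locaux et globaux (SGA~2)}, North-Holland, Amsterdam, 1968.

\bibitem{IM}
V.~A. Iskovskikh and Yu.~I. Manin,
\emph{Three-dimensional quartics and counterexamples to the L\"uroth problem},
Mat. Sb. \textbf{86(128)} (1971), 140--166.

\bibitem{KKPY}
L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y. Yu,
\emph{Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.

\bibitem{Kollar}
J.~Koll\'ar,
\emph{Nonrational hypersurfaces},
J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem{Murre}
J.~P. Murre,
\emph{Reduction of the proof of the non-rationality of a non-singular cubic threefold
to a result of Mumford},
Compos. Math. \textbf{27} (1973), 63--82.

\bibitem{Rosenlicht}
M.~Rosenlicht,
\emph{Some basic theorems on algebraic groups},
Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem{Seidel}
P.~Seidel,
\emph{The equivariant pair-of-pants product in fixed point Floer cohomology},
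Geom. Funct. Anal. \textbf{25} (2015), 942--1007.

\bibitem{Shelukhin}
E.~Shelukhin,
\emph{Pseudo-rotations and Steenrod squares},
J. Mod. Dyn. \textbf{16} (2020), 289--304.

\bibitem{SZ}
E.~Shelukhin and J.~Zhao,
\emph{The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer
cohomology},
J. Symplectic Geom. \textbf{19} (2021), 1101--1188.

\end{thebibliography}

\end{document}
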